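\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}

\title{Optimally many isomorphic rainbow trees in\\ properly edge-coloured complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge-coloured graph is rainbow if no colour appears on it twice. Kaneko, Kano, and Suzuki conjectured that every properly edge-coloured $K_n$ with $n\geq5$ has $\lfloor n/2\rfloor$ edge-disjoint rainbow spanning trees. We prove this for all large $n$. Moreover, the trees can all be taken to be copies of one tree of maximum degree $3$, which does not depend on the colouring. We also show that if the colouring is only assumed to use each colour at most $n/2$ times, then there are $n/2-O(\log^2n)$ edge-disjoint rainbow spanning trees.
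\end{abstract}

\section{Introduction}
How many edge-disjoint rainbow spanning trees must a properly edge-coloured $K_n$ contain, and can these trees be isomorphic? Here a colouring is \emph{proper} if edges sharing a vertex have different colours, and a subgraph is \emph{rainbow} if no colour appears on it twice. Counting edges shows that there is room for at most $\lfloor n/2\rfloor$ trees.

The oldest problem of this kind is Euler's problem on orthogonal Latin squares, which asks for a decomposition of a coloured $K_{n,n}$ into rainbow perfect matchings. Such a decomposition exists only for some colourings. For trees, three conjectures predict that the counting bound is always attained.

\begin{conjecture}[Brualdi and Hollingsworth \cite{BH}]\label{ConjBH}
For even $n\geq 6$, every properly $(n-1)$-edge-coloured $K_n$ decomposes into rainbow spanning trees.
\end{conjecture}
\begin{conjecture}[Constantine \cite{Con}]\label{ConjCon}
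For even $n\geq 6$, every properly $(n-1)$-edge-coloured $K_n$ decomposes into isomorphic rainbow spanning trees.
\end{conjecture}
\begin{conjecture}[Kaneko, Kano, and Suzuki \cite{KKS}]\label{ConjKKS}
For $n\geq 5$, every properly edge-coloured $K_n$ contains $\lfloor n/2\rfloor$ edge-disjoint rainbow spanning trees.
\end{conjecture}
Pokrovskiy and Sudakov \cite{PS} state Conjecture~\ref{ConjKKS} with the further requirement that the trees are isomorphic. In that form it contains the other two.

The first results gave two or three trees \cite{BH,KKS}. Horn \cite{Horn} found linearly many trees in $(n-1)$-colourings. For arbitrary proper colourings, linear bounds are due to Balogh, Liu, and Montgomery \cite{BLM} and to Pokrovskiy and Sudakov \cite{PS}, who found $10^{-6}n$ edge-disjoint rainbow copies of a fixed spanning spider. Montgomery, Pokrovskiy, and Sudakov \cite{MPS} then obtained $(1-o(1))n/2$ trees, without requiring them to be isomorphic. Approximate decompositions into nearly spanning rainbow paths were found in \cite{KKKO,MPS}. Glock, K\"uhn, Montgomery, and Osthus \cite{GKMO} proved Conjectures~\ref{ConjBH} and~\ref{ConjCon} for large $n$. Their proof uses that every colour is a perfect matching, and they asked for an extension to all proper colourings.

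A weaker assumption has also been studied. A colouring is \emph{$b$-bounded} if each colour has at most $b$ edges, and \emph{locally $b$-bounded} if each colour has at most $b$ edges at any vertex. Proper colourings of $K_n$ are $n/2$-bounded and locally $1$-bounded. In $n/2$-bounded colourings, Akbari and Alipour \cite{AA} found two edge-disjoint rainbow spanning trees, Carraher, Hartke, and Horn \cite{CHH} found $\Omega(n/\log n)$, and recently Xu \cite{Xu} found $(1-o(1))n/2$.

To our knowledge, then, the best bounds for general proper colourings were $(1-o(1))n/2$ spanning trees and $10^{-6}n$ isomorphic spanning trees. We obtain the exact answer to both questions for large $n$.

\begin{theorem}\label{TheoremMain}
There is an $\varepsilon>0$ such that for every sufficiently large $n$ there is an $n$-vertex tree $T$ of maximum degree $3$ with the following property. Every $n/2$-bounded, locally $n^{\varepsilon}$-bounded edge-colouring of $K_n$ contains $\lfloor n/2\rfloor$ edge-disjoint rainbow copies of $T$. In particular, every proper edge-colouring of $K_n$ does.
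\end{theorem}

This proves Conjecture~\ref{ConjKKS} for large $n$, including its isomorphic form. The degree $3$ cannot be lowered when $n$ is a power of $2$, since then some proper colouring has no rainbow Hamilton path \cite{MM}. Without any local assumption, we reduce the error in Xu's bound from $o(n)$ to $O(\log^2n)$.

\begin{theorem}\label{TheoremBounded}
Every $n/2$-bounded edge-colouring of $K_n$ contains $n/2-O(\log^2 n)$ edge-disjoint rainbow spanning trees.
\end{theorem}

\subsection*{Notation}
Throughout, $n$ is large, $V=V(K_n)$, and $k=\lfloor n/2\rfloor$. Let $G_0=K_n$ if $n$ is even, and let $G_0$ be $K_n$ minus a matching of size $k$ if $n$ is odd. Thus $G_0$ has $k(n-1)$ edges, and its degrees are $2k-1$ or $2k$. Constants hidden in $O(\cdot)$ are absolute. Our uses of the inequalities of Chernoff and McDiarmid have failure probability $\exp(-n^{\Omega(1)})$, and we take union bounds over polynomially many such events without comment.

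\section{Proof sketch}
We outline the proof of Theorem~\ref{TheoremMain}. The $k$ trees are indexed by $[k]$ and are built simultaneously. There are three steps.
\begin{enumerate}[(1)]
\item Merge colours into large classes, and decide which classes each tree will use.
\item Build in each tree a small structure that can absorb leftover vertices, classes, and edges.
\item Cover almost everything else with caterpillars, leaving so little that it can be absorbed.
\end{enumerate}

Step (1) is what replaces the assumption that every colour is a perfect matching. A class with $s$ edges is given to $s$ random trees, and a small correction makes every tree receive the right number of classes. Merging very small colours can create a class that is concentrated at a few vertices. When this threatens to happen, we instead distribute those colours, and all edges at those vertices, among the trees at the outset.

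Step (2) uses the nested absorbers of Glock, K\"uhn, Montgomery, and Osthus \cite{GKMO}, which in turn use Montgomery's robustly matchable graphs \cite{Mon}. A tree contains \emph{slots}. Each slot offers several edges, any one of which completes the same shape. The edges that the vertex slots do not use can be absorbed later, and so can the classes. We build the slots greedily.

The price of a greedy construction is that the remaining graph is irregular. Step (3) corrects for this. A vertex can be a leaf of a caterpillar or lie on its spine, and by adjusting the probabilities of these roles we obtain an exact fractional decomposition of what remains. A hypergraph matching theorem rounds it with a polynomially small error.

The proof of Theorem~\ref{TheoremBounded} is independent of this and much shorter, so we give it first.

\section{Many rainbow trees in bounded colourings}
We follow the scheme of Xu \cite{Xu}. He removes trees one at a time, each time merging colours, sampling a sparse weighting, and rounding it by matroid intersection. The difference is that we track the Laplacian of the remaining graph, rather than a family of edge counts. This lets the process run for much longer.

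We use Tropp's matrix Freedman inequality \cite{Tropp} in the following form. Let $Y_1,Y_2,\dots$ be a finite martingale difference sequence of symmetric $n\times n$ matrices. If always $\|Y_j\|\leq \rho$ and $\|\sum_j\mathbb E(Y_j^2\mid Y_1,\dots,Y_{j-1})\|\leq\sigma^2$, then
\begin{equation}\label{EqFreedman}
\mathbb P\Big(\max_s\Big\|\sum_{j\leq s}Y_j\Big\|\geq a\Big)\leq 2n\exp\Big(-\frac{a^2/2}{\sigma^2+\rho a/3}\Big).
\end{equation}

For a weighting $x$ of $E(K_n)$, let $L(x)=\sum_{uv}x_{uv}(\mathbf e_u-\mathbf e_v)(\mathbf e_u-\mathbf e_v)^{\mathsf T}$. We identify a graph with its indicator weighting. Let $\Pi$ be the orthogonal projection onto the vectors with sum zero. Call $x$ \emph{$\delta$-uniform} if it is non-negative, has total weight $n-1$, and satisfies $\|L(x)-2\Pi\|\leq\delta$.

\begin{lemma}\label{LemmaPolytope}
Let $x$ be $0.1$-uniform, and let its support be partitioned into classes of weight at most $1$. Then $x$ is a convex combination of spanning trees having at most one edge in each class.
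\end{lemma}
\begin{proof}
All weighted degrees lie between $1.89$ and $2.1$, and the edges leaving a set of $s$ vertices have weight at least $1.9s(1-s/n)$. So for $2\leq s\leq n/2$, a set of $s$ vertices spans weight at most $0.1s+0.95s^2/n\leq s-1$. For $s>n/2$, the edges meeting its complement have weight at least $\frac12(1.89+0.95)(n-s)\geq n-s$, so again the set spans weight at most $s-1$. Thus $x$ lies in the polytopes of the graphic matroid and of the partition matroid. By Edmonds' theorem \cite{Edm}, it is a convex combination of common independent sets. These have average size $n-1$, so they are spanning trees.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremBounded}]
Let $h=\lceil K\log n\rceil$ and $t_0=\lceil Kh\log n\rceil$, where $K$ is a large constant. For $t=k,k-1,\dots$, we maintain a $t$-bounded graph $G^t$ with $t(n-1)$ edges, starting from $G^k=G_0$. Put $x^t=G^t/t$, and note that $x^k$ is $3/k$-uniform. We stop when $t=t_0$ or when $x^t$ is not $0.05$-uniform.

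At step $t$, merge the colours of $G^t$ into classes of size at most $t$, at most one of which has size at most $t/2$. From each class $E$, sample $h$ edges independently and uniformly, each sample adding $|E|/(th)$ to the weight of its edge. The resulting weighting $y$ has mean $x^t$ and gives each class $E$ weight exactly $|E|/t$. Each sample contributes to $L(y)$ a positive semidefinite matrix $M$ with $M^2\preceq (2/h)M$. So (\ref{EqFreedman}), with $\rho,\sigma^2=O(1/h)$, shows that $y$ is $0.1$-uniform with probability at least $1-n^{-10}$. Condition on this, and use Lemma~\ref{LemmaPolytope} to choose a random rainbow spanning tree $T_t$ with edge probabilities $y$. A colour with $t$ edges is a class of weight $1$, so it appears in $T_t$. Hence $G^{t-1}=G^t\setminus E(T_t)$ is $(t-1)$-bounded.

Outside one class, all edges in the support of $y$ have weight at least $1/(2h)$. Therefore $T_t$ has maximum degree at most $5h$, and $\|L(T_t)\|\leq 10h$. In what follows, expectations are conditional on the earlier steps. Conditioning on uniformity changed each edge probability by at most $2n^{-10}$, so $\|\mathbb EL(T_t)-L(x^t)\|\leq n^{-8}$. We have
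$$L(x^{t-1})-L(x^t)=\frac{L(x^t)-L(T_t)}{t-1}.$$
Up to an error of norm $n^{-8}$, this is the martingale difference $(\mathbb EL(T_t)-L(T_t))/(t-1)$. It has norm $O(h/t)$. Since $L(T_t)^2\preceq10hL(T_t)$, its conditional variance has norm $O(h/t^2)$. Apply (\ref{EqFreedman}) to the stopped process, with $\rho,\sigma^2=O(h/t_0)$ and $a=0.04$. With positive probability every $x^t$ is $0.05$-uniform, and then we obtain $k-t_0$ trees.
\end{proof}

\section{Isomorphic trees in locally bounded colourings}
In this section we prove Theorem~\ref{TheoremMain}. Set
$$\varepsilon=10^{-9},\qquad \zeta=10^{-4},\qquad \lambda=n^{\varepsilon},\qquad p=\lambda^{-300},$$
$$m_1=\lceil2pn\rceil,\qquad m_2=400m_1,\qquad m_3=\lceil p^{1/3}n\rceil,\qquad t_1=\lceil n^{1-\zeta/3}\rceil,\qquad t_2=3m_1+t_1.$$

\subsection*{The tree}
Take the complete binary tree with $128$ leaves and replace each pendant edge by a path of length $3$. Call the resulting rooted tree $B$. Let $B_1$ be $B$ with a new vertex joined to one leaf. Let $B_2$ consist of two copies of $B$ and an edge between a leaf of each, rooted at the root of the first copy. By symmetry, it does not matter which leaves are used.

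Let $N_1=3m_1$ and $N_2=3m_2+1000m_3$. Form an infinite tree from a ray $s_1s_2\dots$, called the \emph{spine}, as follows. Join each of the first $N_1$ spine vertices to the root of its own copy of $B_1$, and each of the next $N_2$ to the root of its own copy of $B_2$. Give each later $s_j$ a pendant leaf, called a \emph{tooth}, if and only if $j\equiv1,2\pmod 4$. We call this later part the \emph{caterpillar}. List the vertices along the spine, each $s_j$ being followed by the vertices hanging from it. The tree $T$ is induced by the first $n$ vertices. It depends only on $n$ and has maximum degree $3$.

\subsection*{Auxiliary lemmas}
We need the following case of a theorem of Ehard, Glock, and Joos.

\begin{theorem}[{\cite[Theorem 1.2]{EGJ}}]\label{TheoremEGJ}
Let $D$ be large and $\gamma=1/1600$. Let $\mathcal H$ be a $4$-uniform hypergraph with degrees at most $D$, codegrees at most $D^{1/2}$, and at most $\exp(D^{\gamma^2})$ edges. Suppose we are given at most $\exp(D^{\gamma^2})$ non-negative functions $\omega$ on $E(\mathcal H)$, each with $\omega(E(\mathcal H))\geq D^{3/2}\max\omega$. Then $\mathcal H$ has a matching $M$ with $\omega(M)=(1\pm D^{-\gamma})\omega(E(\mathcal H))/D$ for all of them.
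\end{theorem}

The next lemma is a convenient form of Montgomery's robustly matchable graphs. Its last assertion comes from the switching argument of Sauer and Spencer \cite{SS}.

\begin{lemma}\label{LemmaTemplate}
Let $m$ be large, $0\leq t\leq m$, and $Z\subseteq Q$ with $|Z|\leq m$ and $|Q|=3m+t$. There is a family of $3m$ non-empty subsets of $Q$, each of size at most $100$ and with each element in at most $100$ of them, such that $Q\setminus Z'$ is a system of distinct representatives for every $Z'\subseteq Z$ of size $t$. Given a graph $\Gamma$ on $Q$ of maximum degree $d\leq m/10^5$, the subsets can be chosen to be independent in $\Gamma$.
\end{lemma}
\begin{proof}
Montgomery \cite{Mon} proved that there is a bipartite graph of maximum degree at most $100$ with parts $W$ and $Y_1\cup Y_2$, where $|W|=3m$ and $|Y_1|=|Y_2|=2m$, in which $W$ has a perfect matching to $Y_1\cup Y'$ for every $m$-set $Y'\subseteq Y_2$. Delete $m-t$ vertices of $Y_2$, and label the rest of $Y_1\cup Y_2$ by $Q$ so that $Z$ lies in $Y_2$. The neighbourhoods of the vertices of $W$ form the required family.

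Call an edge of $\Gamma$ bad if its ends have a common neighbour in $W$. Suppose $q\in Y_j$ lies in a bad edge. For all but at most $3\cdot10^4d<m$ choices of $q'\in Y_j$, swapping the labels $q$ and $q'$ leaves neither in a bad edge. Repeating this removes all bad edges.
\end{proof}

The last lemma corrects the degrees of a weighted graph by the familiar device of shifting weight along alternating paths.

\begin{lemma}\label{LemmaCorrection}
Let $\Gamma$ be a bipartite graph with parts $W,W'$ of size $N$, in which all $a\in W$ and $b\in W'$ are joined by at least $\theta N^2$ walks of length $3$. Let $\xi:W\cup W'\to[-\eta,\eta]$ satisfy $\xi(W)=\xi(W')$. Then there is $f:E(\Gamma)\to\mathbb R$ with $|f|\leq9\eta/(\theta N)$ and $\sum_{e\ni v}f(e)=\xi(v)$ for all $v$.
\end{lemma}
\begin{proof}
First let $\xi$ be non-negative and not identically zero. For each $a,b$, divide $\xi(a)\xi(b)/\xi(W)$ equally among the walks from $a$ to $b$. Add the share of each walk to its first and last edges, and subtract it from its middle edge. This gives the right sums. An edge changes by at most $\eta/(\theta N)$ in each of the three positions. In general, apply this to $\xi+\eta$ and to the constant $\eta$, and subtract.
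\end{proof}

\subsection*{Step 1: Palettes}
We will group most colours of $G_0$ into disjoint \emph{classes}. A class $c$ is a set of colours, $E_c$ is the set of edges of $G_0$ with these colours, and $c(e)$ is the class of $e$. Edges of $G_0$ in no class are \emph{stray}. Each tree $i$ receives a set $C_i$ of classes, its \emph{palette}, and we write $I_c=\{i:c\in C_i\}$. There will also be a set $X$ of exceptional vertices, and we write $V'=V\setminus X$. For $u,v\in V'$, possibly equal, an \emph{$i$-link} from $u$ to $v$ is a walk $uww'v$ with $w,w'\in V'\setminus\{u,v\}$ whose edges lie in three different classes of $C_i$.

\begin{observation}\label{ObsLinks}
Suppose each $E_c$ has maximum degree at most $\Delta$, and fix $u,v\in V'$. Of the links from $u$ to $v$, at most $2n$ have a given inner vertex, $O(\Delta n)$ use a given class, and at most $3dn$ use an edge of a given graph of maximum degree $d$.
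\end{observation}

\begin{lemma}\label{LemmaPalettes}
Given a $k$-bounded, locally $\lambda$-bounded colouring of $G_0$, there are $\Delta\in\{\lambda^2,\lambda^{21}\}$, classes, palettes, a set $X$, and edge-disjoint rainbow forests $P_1,\dots,P_k$ such that the following hold with $\beta=\Delta^{-3}$.
\begin{enumerate}[(a)]
\item Each $E_c$ has maximum degree at most $\Delta$, and $k/4\leq|E_c|=|I_c|\leq k$.
\item $P_i$ has $b_i=n-1-|C_i|$ stray edges. Its other edges lie in distinct classes of $C_i$.
\item Each $P_i$ contains $X$, and every edge of $G_0$ meeting $X$ lies in some $P_i$. Each component of $P_i$ is an edge in $V'$, or a star or double star of maximum degree at most $3$ whose centres are in $X$ and whose other vertices are in $V'$.
\item Each $P_i$ has $O(\beta n)$ vertices. Each vertex of $V'$ and each class has $O(\beta n)$ edges in $\bigcup P_i$.
\item For all $i$ and $u,v\in V'$ there are at least $n^2/100$ $i$-links from $u$ to $v$.
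\item For all $i$ and $u\in V'$ we have $\sum_{e\ni u,\ c(e)\in C_i}1/|E_{c(e)}|=2+O(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Forming classes.} Call a colour \emph{tiny} if it has at most $k/\lambda$ edges. Each colour with at least $k/4$ edges becomes a class. Group the other non-tiny colours into classes of size between $k/4$ and $k/2$, until fewer than $k/4$ of their edges remain. These remaining edges will be stray. They form a graph of maximum degree at most $\lambda^2$, and so does each class. Call a class \emph{roomy} if it has at most $(1-10^{-4})k$ edges. Let $m$ be the number of edges with tiny colours, and let $\gamma=\lambda^{-20}$.

If $m\geq\gamma k^2$, create $\lfloor2m/k\rfloor$ new classes and put each tiny colour into a random one. If $m<\gamma k^2$ and there are at least $10^5\gamma k$ roomy classes, put each tiny colour into a random roomy class. In either case, Chernoff's inequality shows that we can keep all class sizes between $k/4$ and $k$, and all degrees in a class $O(1/\gamma)$. We then set $\Delta=\lambda^{21}$ and $X=\emptyset$.

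In the remaining case, the edges with tiny colours are stray as well. Set $\Delta=\lambda^2$, and let $X$ consist of the vertices in more than $\lambda^{-10}n$ such edges. Then $|X|\leq\lambda^{-10}n$, and each vertex lies in only $o(n)$ edges of roomy classes. In all three cases, each vertex of $V'$ lies in $O(\beta n)$ stray edges, and there are $O(\beta n^2)$ stray edges in total.

\emph{Allocating stray edges.} For $x\in X$, consider two sets of edges from $x$ to $V'$: those with tiny colours, and those in non-roomy classes. Call either set a \emph{fan} if it has at least $k/100$ edges. An edge of $G_0$ is \emph{loose} if it is stray or meets $X$, and lies in no fan. Every vertex lies in at most $k/40$ loose edges. So the fans at $x$ have between $k$ and $2k$ edges in total.

Say that two loose stray edges conflict if they share a vertex or a colour. Each conflicts with at most $k/20+k/4<k$ others. The Hajnal--Szemer\'edi theorem \cite{HS} says that a graph of maximum degree less than $k$ splits into $k$ independent sets whose sizes differ by at most one. Hence the loose stray edges split into rainbow matchings $P_1,\dots,P_k$ of such sizes. Order them with the larger ones first.

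View $[k]$ as a cycle, and place a pointer just after the last of the larger matchings. Go through $x\in X$. If $x$ has a fan of $a$ stray edges, assign to this fan the next $a$ indices starting at the pointer, and advance the pointer by $a$. If $x$ has a fan of $a'$ class edges, assign to it the next $a'$ indices starting at the pointer, without moving the pointer. Every index is assigned once or twice at $x$. Let $b_i$ be $e(P_i)$ plus the number of times $i$ was assigned to a fan of stray edges. The numbers $b_i$ differ by at most one, and $\sum_i(n-1-b_i)=\sum_c|E_c|$.

\emph{Choosing palettes.} Independently for each $c$, let $I_c$ be a uniformly random subset of $[k]$ of size $|E_c|$. For fixed $i$, the events $c\in C_i$ are independent and have probabilities $|E_c|/k\geq1/4$. There are at most $4n$ classes. By McDiarmid's inequality we may assume that $|C_i|=n-1-b_i\pm n^{0.6}$ and that
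\begin{equation}\label{EqPaletteDegree}
\sum_{e\ni u,\ c(e)\in C_i}\frac1{|E_{c(e)}|}=\frac{d^*(u)}k+O(n^{-0.3})\quad\text{for all $i$ and $u\in V$},
\end{equation}
where $d^*(u)$ is the number of class edges at $u$. For $u,v\in V'$, there are $(1-o(1))n^2$ walks $uww'v$ in $V'$ whose edges lie in three different classes. So, using Observation~\ref{ObsLinks}, we may also assume that there are at least $n^2/70$ $i$-links from $u$ to $v$.

Suppose $|C_i|>n-1-b_i$ and $|C_j|<n-1-b_j$. Then $|C_i|>|C_j|$, so we can move a class of $C_i\setminus C_j$ from $C_i$ to $C_j$. Repeat this until every palette has the right size. Each palette only grows or only shrinks, so it changes by at most $n^{0.6}$ classes. Thus (\ref{EqPaletteDegree}) still holds, and we have (a), (e), and (f).

\emph{Placing the edges at $X$.} Take the loose class edges $e$ in turn. Add $e$ to some $P_i$ with $i\in I_{c(e)}$ that contains neither an end of $e$ nor an edge of its class. At most $k/20+\Delta|X|<k/4$ indices are excluded, so this is possible. Each $P_i$ is still a matching.

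Split each fan, together with its sequence of indices, into two halves. Each half has at least $k/200-1$ edges and the same number of distinct indices. Treat the halves in turn. An edge $xv$ of the half is \emph{allowed} for an index $i$ if $v\notin P_i$, if $P_i$ has no edge of the same colour or class, and if $c(xv)\in C_i$ in case $xv$ is a class edge. We will match the edges to allowed indices and add them to the corresponding forests. At all times each $P_i$ has $O(\lambda^{-10}n)$ vertices, and each $v\in V'$ lies in $O(\lambda^{-10}n)$ forests. So the first two conditions exclude $o(k)$ indices for each edge and $o(k)$ edges for each index.

The third condition excludes at most $10^{-4}k$ indices for each edge, since its class is not roomy. Only $o(n)$ edges at $x$ are in roomy classes, so
$$\sum_{e\ni x}\frac1{|E_{c(e)}|}\leq \frac{d^*(x)}{(1-10^{-4})k}+o(1),$$
where the sum is over class edges. Comparing with (\ref{EqPaletteDegree}), we see that the third condition excludes at most $k/1000$ edges for each index. Hence every edge is allowed for more than half of the indices, and conversely. Hall's theorem gives the required matching.

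In each $P_i$, every $x\in X$ now has one or two fan edges, which lead to leaves, and at most one loose edge. This gives (b), (c), and (d).
\end{proof}

\subsection*{Step 2: Absorbers}
Fix the objects given by Lemma~\ref{LemmaPalettes}. During the construction each tree \emph{takes} vertices and classes, and edges are taken once and for all. To begin with, tree $i$ has taken the vertices, classes, and edges of $P_i$. The vertices of $V'$ and classes of $C_i$ not taken by $i$ are \emph{available} to $i$. Class edges that have not been taken are also called available.

We call the construction \emph{$\eta$-sparse} if each tree has taken $O(\eta n)$ vertices and classes, each vertex of $V'$ and each class has been taken by $O(\eta n)$ trees, and each vertex of $V'$ and each class contains $O(\eta n)$ taken edges. At present it is $\beta$-sparse. A tree $i$ can make three kinds of \emph{move}, each of which takes only available objects.
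\begin{enumerate}[(M1)]
\item Given $u\in V'$, take an edge $uw$, its class, and the vertex $w$.
\item Given distinct $u,v\in V'$, take the edges, classes, and inner vertices of an $i$-link from $u$ to $v$.
\item Given $c\in C_i$, take an edge of $E_c$ and both its ends.
\end{enumerate}
The next lemma holds whichever objects are declared to be available at the start.

\begin{lemma}\label{LemmaGreedy}
Suppose that each move (M2) can be made in at least $\theta n^2$ ways, and each move (M3) in at least $\theta n$ ways. Let $\Delta\sqrt\kappa=o(\theta)$. Consider a sequence of moves, each of which may depend on the outcome of the earlier ones, in which every tree makes $O(\kappa n)$ moves. Suppose that each vertex and class is given in $O(\kappa n)$ moves, not counting up to three moves for each tree that took it during the sequence. Then all the moves can be made so that the objects they take are $\sqrt\kappa$-sparse.
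\end{lemma}
\begin{proof}
Call a vertex or class full once $\sqrt\kappa n$ trees have taken it during the sequence, and never take a full one. There are $O(\kappa n^2)$ moves, so $O(\sqrt\kappa n)$ vertices and classes are full. A move takes an edge at a vertex or in a class only if it takes or is given that vertex or class. So each vertex and class contains $O(\sqrt\kappa n)$ edges taken by the moves. By Observation~\ref{ObsLinks}, only $O(\Delta\sqrt\kappa n^2)$ choices for (M2) have been lost, and similarly only $O(\Delta\sqrt\kappa n)$ for (M3). For (M1), use the first edge of a link.
\end{proof}

While the construction is $\beta$-sparse, Lemma~\ref{LemmaPalettes} and Observation~\ref{ObsLinks} show that we may use Lemma~\ref{LemmaGreedy} with $\theta=1/200$ and any $\kappa\leq\beta$. Since $p^{1/4}\leq\beta$, the construction will stay $\beta$-sparse until we come to build the heads below.

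\medskip\noindent\emph{Reserves.} For each $i$, let $Z_i$ be a set of available vertices and $A_i$ a set of available classes. Let $R$ be a set of available edges. Choose all of these by including each object independently with probability $p$, and mark them as taken. By the inequalities of Chernoff and McDiarmid, we may assume that these objects are $p$-sparse, that $|Z_i|,|A_i|\leq2pn$, and that the following hold.
\begin{enumerate}[(R1)]
\item For all $i$ and distinct $u,v\in V'$, at least $p^8n^2/300$ $i$-links from $u$ to $v$ have their inner vertices in $Z_i$, their classes in $A_i$, and their edges in $R$.
\item For all $c\in C_i$, at least $p^3k/6$ edges of $E_c\cap R$ lie inside $Z_i$.
\item For every class edge $uv$ in $V'$, at least $p^3k/6$ indices $i$ have $u,v\in Z_i$ and $c(uv)\in A_i$.
\end{enumerate}
For (R1), a vertex, a class, or an edge at $u$ or $v$ affects $O(\Delta n)$ links, and any other edge affects at most two. So the deviation is $O(\Delta n^{1.6})$.

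We now create three kinds of slot. A slot belongs to one tree and is a set of at most $100$ disjoint edges, called its \emph{options}. To \emph{pad} a set means to enlarge it with a uniformly random set of available objects, which are then taken. The sparseness of padded sets follows from Chernoff's inequality.

\medskip\noindent\emph{Vertex slots.} Pad $Z_i$ to a set $Q^1_i$ of $3m_1+t_1$ vertices, and apply Lemma~\ref{LemmaTemplate} with $Z=Z_i$. For each of the $3m_1$ subsets, make a move (M1) from each of its elements. The resulting edges form a slot of tree $i$. We use Lemma~\ref{LemmaGreedy} with $\kappa=p$.

\medskip\noindent\emph{Class slots.} Call a class \emph{flexible for $i$} if it lies in $A_i$ or appears in a vertex slot of $i$. There are at most $2pn+300m_1\leq m_2$ such classes. Pad them to a set $Q_i^2$ of $3m_2+t_2$ classes, and apply Lemma~\ref{LemmaTemplate} with $Z$ the set of flexible classes. For each of the $3m_2$ subsets, make a move (M3) for each of its classes. The resulting edges form a slot of tree $i$. The number $t(c)$ of indices $i$ with $c\in Q^2_i$ is $O(p^{1/2}n)$, so we can use Lemma~\ref{LemmaGreedy} with $\kappa=p^{1/2}$.

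\medskip\noindent\emph{Edge slots.} Call an edge \emph{flexible} if it lies in $R$ or is an option of a vertex slot or class slot. Each $E_c$ has $O(p^{1/2}n)\leq m_3$ flexible edges. Pad them within $E_c$ to a set $Q_c^3$ of $3m_3+t(c)$ edges. Each vertex lies in $O(p^{1/4}n)$ edges of $\bigcup_cQ_c^3$. Apply Lemma~\ref{LemmaTemplate} to $Q_c^3$, with $Z$ the set of its flexible edges and with two edges adjacent in $\Gamma$ if they meet. This gives $3m_3$ matchings in $E_c$, which are the edge slots of class $c$.

Assign the edge slots to trees one at a time. A slot of class $c$ goes to some $i\in I_c$ that has fewer than $1000m_3$ edge slots, and to which $c$ and all vertices of the slot are available. Tree $i$ then takes $c$ and these vertices. There are at most $12m_3n$ edge slots, so at most $k/40+O(\beta n)<|I_c|$ indices are excluded. Let $e_i$ be the number of edge slots of tree $i$.

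\medskip\noindent\emph{Heads.} Next we embed an initial part of $T$ for each $i$, leaving out one edge for each slot. Give each vertex slot its own copy of $B_1$, and each class slot and edge slot its own copy of $B_2$. For a vertex slot, the ends of the options outside $Q_i^1$ will be distinct leaves of $B$, and we omit the extra vertex of $B_1$. For the other slots, each option will join a leaf of the first copy of $B$ to a leaf of the second, and we omit the edge between the two copies. Copies of $B_2$ without a slot will be embedded in full.

The caterpillar has adjacent spine vertices of degrees $(2,2)$, $(2,3)$, and $(3,3)$. So, by Lemma~\ref{LemmaPalettes}(c), we can position each component of $P_i$ in the caterpillar so that its vertices in $X$ already have their full degree. Place these components in order, with between three and six spine edges from each to the next. After a further gap of between three and six edges, end at a spine vertex $s_h$ with $4\mid h$. Choose an available vertex $w_i$ to be $s_h$, with $w_1,\dots,w_k$ distinct, and take it.

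Everything else up to $s_h$ can be embedded by moves. Build the spine backwards from $w_i$, using (M2) to reach each component of $P_i$ and (M1) otherwise, and add the missing teeth by (M1). Grow each copy of $B$ by (M1), using (M2) to reach its prescribed leaves. The second copy of $B$ in a slot is grown from one of its prescribed leaves. Lemma~\ref{LemmaGreedy} applies with $\kappa=\beta$, and afterwards the construction is $\sqrt\beta$-sparse.

Let $H_i\supseteq P_i$ be the resulting forest. It contains no options, and it has $3m_2+e_i+1$ components. Its vertices are those taken by $i$ outside $Q_i^1$. Adding one option from each slot, with distinct ends in $Q^1_i$ for the vertex slots, gives a copy of the part of $T$ up to $s_h$.

\medskip
Let $U_i$ and $D_i$ be the sets of vertices and classes that are still available to $i$. Let $G$ be the graph of available edges, and let $J_c=\{i:c\in D_i\}$.

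\begin{observation}\label{ObsCounts}
We have $|U_i|=|D_i|$ for every $i$, and $|E_c\cap E(G)|=|J_c|$ for every $c$.
\end{observation}
\begin{proof}
Tree $i$ has taken $|H_i|+3m_1+t_1$ vertices. It has taken
$$(e(H_i)-b_i)+e_i+(3m_2+t_2)=|H_i|-1-b_i+t_2$$
of its $n-1-b_i$ classes. As $t_2=3m_1+t_1$, the first claim follows.

The taken edges of $E_c$ are those in the forests $H_i$ and the $3m_3+t(c)$ edges of $Q_c^3$. The trees that have taken $c$ are those with an edge of $E_c$ in $H_i$, the $3m_3$ trees with an edge slot of class $c$, and the $t(c)$ trees with $c\in Q_i^2$. As $|E_c|=|I_c|$, the second claim follows.
\end{proof}

\subsection*{Step 3: Nearly spanning forests}
Let $\ell=4\lceil n^{0.1}\rceil$. Suppose each vertex of a set is either labelled as a tooth or placed in one of the layers $1,\dots,\ell$. We give the vertices \emph{ports}. A tooth has one port. A vertex in layer $j$ has a forward port if $j<\ell$, a backward port if $j>1$, and a side port if $j\equiv1,2\pmod4$. An edge may join a forward port in layer $j$ to a backward port in layer $j+1$, or the port of a tooth to a side port.

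A \emph{layered forest} is a graph of such edges that uses each port at most once. A vertex of it is \emph{incomplete} if it has an unused port or lies in layer $1$ or $\ell$. Each component contains an incomplete vertex. Each component can also be positioned in the caterpillar so that only its incomplete vertices lack neighbours.

\begin{lemma}\label{LemmaBulk}
There are edge-disjoint layered forests $F_1,\dots,F_k\subseteq G$, where $V(F_i)=U_i$ and the edges of $F_i$ lie in distinct classes of $D_i$, with the following properties.
\begin{enumerate}[(i)]
\item Each $F_i$ has at most $n^{1-\zeta}$ incomplete vertices, and each vertex is incomplete in at most $n^{1-\zeta}$ of the forests.
\item Each $F_i$ misses at most $n^{1-\zeta}$ classes of $D_i$, and each class $c$ is missed by at most $n^{1-\zeta}$ forests $F_i$ with $i\in J_c$.
\item Each vertex and each class contains at most $n^{1-\zeta}$ edges of $G\setminus\bigcup E(F_i)$.
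\end{enumerate}
\end{lemma}
\begin{proof}
Put $\eta=\Delta\sqrt\beta=o(1)$. Let $G_i$ consist of the edges of $G$ that lie inside $U_i$ and have class in $D_i$.

\emph{Sharing edges between trees.} Fix $c$, and join $e\in E_c\cap E(G)$ to $i\in J_c$ if $e\in G_i$. By Observation~\ref{ObsCounts} and sparseness, this bipartite graph has parts of the same size $(1-O(\eta))|E_c|$, and each of its vertices has $O(\eta n)$ non-neighbours. Give its edges weight $1/|E_c|$, and use Lemma~\ref{LemmaCorrection} to make all weighted degrees equal to $1$. Doing this for every $c$ gives weights $x_i(e)=(1+O(\eta))/|E_{c(e)}|$ on each $G_i$, with
\begin{equation}\label{EqShares}
\sum_ix_i(e)=1\quad(e\in G),\qquad\qquad\sum_{e\in E_c}x_i(e)=1\quad(c\in D_i).
\end{equation}

\emph{Sharing edges between roles.} Fix $i$, and suppress it in the notation. By Lemma~\ref{LemmaPalettes}(f) and sparseness, each $u\in U_i$ has weighted degree $d_u=2+O(\eta)$. Put $\pi_u=\frac23(d_u-1)=\frac23+O(\eta)$. Since $\sum_ud_u=2|D_i|=2|U_i|$, we have $\sum_u(1-\pi_u)=\sum_u\pi_u/2$.

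By Lemma~\ref{LemmaPalettes}(e) and Observation~\ref{ObsLinks}, Lemma~\ref{LemmaCorrection} applies to the bipartite double cover of $G_i$ with $\theta=1/200$. So there are weights $y(u,v)=x_i(uv)/6+O(\eta/n)$, on ordered pairs with $uv\in G_i$, such that
$$\sum_vy(u,v)=1-\pi_u,\qquad\sum_vy(v,u)=\pi_u/2.$$
Put $z(uv)=\frac12(x_i(uv)-y(u,v)-y(v,u))$. Both $y$ and $z$ are positive, and
$$\sum_vz(uv)=\tfrac12\big(d_u-(1-\pi_u)-\pi_u/2\big)=\pi_u.$$

\emph{Rounding.} Independently for each $i$ and $u\in U_i$, make $u$ a tooth with probability $1-\pi_u$, and otherwise put it in a uniformly random layer. Define a weighted $4$-uniform hypergraph whose vertices are the edges of $G$, the pairs $(i,c)$ with $c\in D_i$, and the ports of all the trees. Whenever $uv\in G_i$ can join two ports of tree $i$, add a hyperedge consisting of $uv$, $(i,c(uv))$, and these two ports. Its weight is
$$\frac{\ell z(uv)}{\pi_u\pi_v}\ \text{ if $u,v$ are in consecutive layers},\qquad\frac{2y(u,v)}{(1-\pi_u)\pi_v}\ \text{ if $u$ is a tooth}.$$
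All weights are $O(\ell/n)$, and all codegrees are at most $\Delta$.

Given the label of $u$, each of its ports has expected weighted degree exactly $1$, by the three identities above. The expected weight arising from $uv\in G_i$ is
$$2(1-1/\ell)z(uv)+y(u,v)+y(v,u)=(1-O(1/\ell))x_i(uv).$$
So by (\ref{EqShares}), the other vertices of the hypergraph have expected weighted degree $1-O(1/\ell)$. Each of these degrees depends on $O(n)$ labels, and one label changes it by $O(\Delta\ell/n)$. By McDiarmid's inequality we may assume that all weighted degrees are $1+O(n^{-0.1})$. We may also assume that each tree has $O(n/\ell)$ vertices in layers $1$ and $\ell$, and that each vertex is in these layers for $O(n/\ell)$ trees.

Keep each hyperedge independently with probability $n^{0.8}$ times its weight. We obtain a hypergraph $\mathcal H$ with all degrees $(1+O(n^{-0.1}))n^{0.8}$. Consider the following subsets of $V(\mathcal H)$: the ports of one tree, the ports at one vertex of $V$, the pairs $(i,c)$ with a given $i$ or a given $c$, the edges at one vertex, and the edges of one class. Each such set $S$ has size $O(n)$. Apply Theorem~\ref{TheoremEGJ} to the functions $\omega(f)=|f\cap S|$, for all such $S$ with $|S|\geq n^{0.9}$. This gives a matching that misses only $O(n^{1-1/2000})$ elements of each $S$. Its hyperedges define the forests $F_i$, and (i)--(iii) follow.
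\end{proof}

\subsection*{Proof of Theorem~\ref{TheoremMain}}
\begin{proof}
Carry out Steps 1--3. We first use the reserves to join everything outside the absorbers to the heads.

Take the edges $uv$ of $G\setminus\bigcup E(F_i)$ in turn. Give $uv$ to a tree $i$ with $u,v\in Z_i$ and $c(uv)\in A_i$. We require that $i$ has so far received fewer than $n^{1-\zeta/2}$ such edges, none of which meets $uv$ or has its class. By Lemma~\ref{LemmaBulk}(iii), this excludes $O(n^{1-\zeta/2})$ indices, so (R3) provides a suitable one.

Now declare the available objects to be the edges of $R$, and the vertices of $Z_i$ and classes of $A_i$ not used by the edges just given to $i$. By (R1) and (R2), Lemma~\ref{LemmaGreedy} applies with $\theta=p^8/400$ and $\kappa=n^{-\zeta/3}$, since
$$\Delta\sqrt\kappa\leq n^{21\varepsilon-\zeta/6}=o(p^8).$$

Each tree $i$ makes the following moves. For each class of $D_i$ missed by $F_i$, it makes a move (M3). The resulting edges, the edges just given to $i$, and the components of $F_i$ are $O(n^{1-\zeta/2})$ vertex-disjoint pieces, each of which fits in the caterpillar. Starting at $w_i$, we append these pieces to the spine one after another. Before each piece we make at most three moves (M1) to reach the right position modulo $4$, and then one move (M2). We add all missing teeth by (M1). So far $O(n^{1-\zeta/2})<t_1$ vertices of $Z_i$ have been used. Continue along the caterpillar by (M1), in the order in which its vertices are listed, until exactly $t_1$ vertices of $Z_i$ have been used.

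Each tree makes $O(\kappa n)$ moves. Each vertex and class is given sufficiently rarely, by Lemma~\ref{LemmaBulk} and because the $w_i$ are distinct. So all these moves can be made. It remains to choose one option from each slot.

\emph{Vertices.} The forest built for $i$ covers all vertices outside $Q_i^1$. Within $Q_i^1$ it covers exactly $t_1$ vertices, all in $Z_i$. By Lemma~\ref{LemmaTemplate}, we can add one option from each vertex slot so that the forest becomes spanning. From now on, any choice of one option from each remaining slot gives a copy of $T$.

\emph{Classes.} The forest now has $n-1-3m_2-e_i$ edges. Of these, $b_i$ are stray and the rest lie in distinct classes of $C_i$. So it misses exactly $3m_2+e_i$ classes of $C_i$. Outside $Q_i^2$ it misses exactly the $e_i$ classes of its edge slots. Hence it uses exactly $t_2$ classes of $Q_i^2$, and all of them are flexible for $i$. By Lemma~\ref{LemmaTemplate}, we can add one option from each class slot so that every class of $Q_i^2$ is used exactly once.

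\emph{Edges.} The $k$ forests are edge-disjoint. Fix a class $c$. Every tree in $I_c$ now has one edge of $E_c$, apart from the $3m_3$ trees with an edge slot of class $c$. So exactly $3m_3$ edges of $E_c$ are unused. They all lie in $Q_c^3$, and the $t(c)$ used edges of $Q_c^3$ are all flexible. By Lemma~\ref{LemmaTemplate}, the unused edges can be distributed as one option for each edge slot of class $c$.

Doing this for every $c$ gives $k$ edge-disjoint copies of $T$. Each has at most one edge from any class, and its stray edges lie in the rainbow forest $P_i$. Classes share no colours with each other or with stray edges, so every copy is rainbow.
\end{proof}

\section{Concluding remarks}
\subsubsection*{Small complete graphs}
Our proof needs $n$ to be very large. It does not settle Conjectures~\ref{ConjBH}--\ref{ConjKKS} for the remaining values of $n$, and a different method seems necessary for those.

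\subsubsection*{Removing the local bound}
Theorem~\ref{TheoremBounded} falls short of $\lfloor n/2\rfloor$ by $O(\log^2n)$ trees. We do not know whether every $n/2$-bounded colouring of a large $K_n$ has $\lfloor n/2\rfloor$ edge-disjoint rainbow spanning trees. The obstacle for our absorbers is that a colour may be a large star, in which case the vertices that a tree covers and the colours that it uses cannot be chosen independently.

\subsubsection*{Which trees can be used?}
The tree in Theorem~\ref{TheoremMain} cannot be replaced by the spiders of \cite{PS}, which are stars with some edges subdivided once. Suppose that $K_{2k}$ decomposes into spanning spiders. The root of a spider has degree at least $k$ in it, and needs an edge in each of the other $k-1$ spiders. So it has degree exactly $k$ and is a leaf of all the others. Each spider then has just one leaf adjacent to its root. Every edge between two roots joins a root to such a leaf, so $\binom k2\leq k$ and $k\leq3$. It would be interesting to know whether Theorem~\ref{TheoremMain} holds for every bounded degree tree with linearly many leaves.

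\begin{thebibliography}{99}
\bibitem{AA} S. Akbari and A. Alipour, Multicolored trees in complete graphs, J. Graph Theory 54 (2007).
\bibitem{BLM} J. Balogh, H. Liu, and R. Montgomery, Rainbow spanning trees in properly coloured complete graphs, Discrete Appl. Math. 247 (2018).
\bibitem{BH} R. A. Brualdi and S. Hollingsworth, Multicolored trees in complete graphs, J. Combin. Theory Ser. B 68 (1996).
\bibitem{CHH} J. M. Carraher, S. G. Hartke, and P. Horn, Edge-disjoint rainbow spanning trees in complete graphs, European J. Combin. 57 (2016).
\bibitem{Con} G. M. Constantine, Multicolored parallelisms of isomorphic spanning trees, Discrete Math. Theor. Comput. Sci. 5 (2002).
\bibitem{Edm} J. Edmonds, Submodular functions, matroids, and certain polyhedra, in: Combinatorial Structures and their Applications, Gordon and Breach, 1970.
\bibitem{EGJ} S. Ehard, S. Glock, and F. Joos, Pseudorandom hypergraph matchings, Combin. Probab. Comput. 29 (2020).
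\bibitem{GKMO} S. Glock, D. K\"uhn, R. Montgomery, and D. Osthus, Decompositions into isomorphic rainbow spanning trees, J. Combin. Theory Ser. B 146 (2021).
\bibitem{HS} A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H{o}s, in: Combinatorial Theory and its Applications II, North-Holland, 1970.
\bibitem{Horn} P. Horn, Rainbow spanning trees in complete graphs colored by one-factorizations, J. Graph Theory 87 (2018).
\bibitem{KKS} A. Kaneko, M. Kano, and K. Suzuki, Three edge-disjoint multicolored spanning trees in complete graphs, preprint, 2002.
\bibitem{KKKO} J. Kim, D. K\"uhn, A. Kupavskii, and D. Osthus, Rainbow structures in locally bounded colorings of graphs, Random Structures Algorithms 56 (2020).
\bibitem{MM} M. Maamoun and H. Meyniel, On a problem of G. Hahn about coloured Hamiltonian paths in $K_{2^t}$, Discrete Math. 51 (1984).
\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, Adv. Math. 356 (2019). See also Lemma 2.8 of arXiv:1405.6559.
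\bibitem{MPS} R. Montgomery, A. Pokrovskiy, and B. Sudakov, Decompositions into spanning rainbow structures, Proc. Lond. Math. Soc. 119 (2019).
\bibitem{PS} A. Pokrovskiy and B. Sudakov, Linearly many rainbow trees in properly edge-coloured complete graphs, J. Combin. Theory Ser. B 132 (2018).
\bibitem{SS} N. Sauer and J. Spencer, Edge disjoint placement of graphs, J. Combin. Theory Ser. B 25 (1978).
\bibitem{Tropp} J. A. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. 16 (2011).
\bibitem{Xu} B. Xu, Nearly optimal packings of equally sized rainbow forests, arXiv:2609.29351 (2026).
\end{thebibliography}

\end{document}
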